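\documentclass[oneside,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools,esint,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{The sharp exponent in the affine approximation of vector-valued Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional normed space, $Y$ an infinite-dimensional superreflexive space and $1\le p\le\infty$. Let $r_p^{X\to Y}(\e)$ be the largest radius at which every $1$-Lipschitz map from the unit ball of $X$ to $Y$ is guaranteed to be $\e$-close in $L^p$ to an affine map on some ball. We prove that
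\[
\lim_{\e\to0}\frac{\log\log\big(1/r_p^{X\to Y}(\e)\big)}{\log(1/\e)}=\max\Big\{q(Y),\ \frac{np}{n+p}\Big\},
\]
where $q(Y)$ is the infimum of the martingale cotypes of $Y$. For uniform approximation the exponent is $\max\{q(Y),n\}$. When $q(Y)$ is attained, our two bounds for $\log(1/r_p^{X\to Y}(\e))$ differ by a power of $\log(1/\e)$. This answers, at the level of the exponent of $\e$, a question of Hyt\"onen, Li and Naor on the modulus introduced by Bates, Johnson, Lindenstrauss, Preiss and Schechtman.

The approximation theorem rests on the bound of Hong, Xu and Zhang for intrinsic square functions with values in an arbitrary Banach space. Its sharpness comes from two constructions. One spreads the energy of thin bumps by an anisotropic heat flow. The other turns a martingale with many jumps on average into a curve that bends at every location and scale.
\end{abstract}

\maketitle

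\section{Introduction}

The quantitative form of Rademacher's theorem for Banach-valued maps was introduced by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} in their study of nonlinear quotients. Li and Naor \cite{LN} obtained the first explicit bounds and connected them with Bourgain's discretization problem. Later Hyt\"onen, Li and Naor \cite{HLN} and Hyt\"onen and Naor \cite{HN} brought vector-valued Littlewood-Paley theory to the subject. For scalar functions the underlying square function estimate is due to Dorronsoro \cite{Dor}; see \cite{Hyde} for a recent extension to metric measure spaces.

Let $X$ be an $n$-dimensional normed space with unit ball $B_X$, let $Y$ be a Banach space and let $1\le p\le\infty$. As in \cite{HLN}, the \emph{modulus of $L^p$ affine approximability} $r_p^{X\to Y}(\e)$ is the supremum of the $r\ge0$ with the following property. For every $1$-Lipschitz $f:B_X\to Y$ there are a ball $B=y+\rho B_X\subset B_X$ with $\rho\ge r$ and an affine map $\Lambda:X\to Y$ with $\Lip(\Lambda)\le3$ such that
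\begin{equation}\label{def}
\Big(\fint_B\|f(x)-\Lambda(x)\|_Y^p\dd x\Big)^{1/p}\le\e\rho .
\end{equation}
For $p=\infty$ the left side is a supremum, and one recovers the modulus of \cite{BJLPS}. It is proved there that $r_\infty^{X\to Y}(\e)>0$ for all $\e$ if and only if $Y$ is superreflexive.

If $Y$ has martingale cotype $q$, then \cite[Theorem 5]{HN} and \cite[Lemma 4]{HLN} give
\begin{equation}\label{old}
\log\frac1{r_q^{X\to Y}(\e)}\lesssim_{n,q,Y}\e^{-q},\qquad \log\frac1{r_\infty^{X\to Y}(\e)}\lesssim_{n,q,Y}\e^{-(n+q)}.
\end{equation}
In the other direction, the examples of \cite{LN,HLN} give $\log(1/r_\infty^{X\to Y}(\e))\gtrsim\e^{-q}$ for particular targets built from $\ell_q$. Thus even for Hilbert spaces these results place the exponent of $1/\e$ only between $2$ and $n+2$. Question 6 of \cite{HLN} asks for sharp bounds on $r_\infty^{X\to Y}(\e)$ when $X$ is finite-dimensional and $Y$ is uniformly convex, and Question 9 there concerns finite $p$.

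In the present paper we find the exponent of $\e$ for every $p$, every $X$ and every infinite-dimensional superreflexive $Y$. Put
\[
q(Y)=\inf\{q\ge2: Y\text{ has martingale cotype }q\},\qquad \frac1{p_*}=\frac1p+\frac1n .
\]
In particular $p_*=n$ when $p=\infty$. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be an $n$-dimensional normed space, $Y$ an infinite-dimensional superreflexive Banach space and $1\le p\le\infty$. Set $\alpha=\max\{q(Y),p_*\}$. Then
\begin{equation}\label{limit}
\lim_{\e\to0}\frac{\log\log\big(1/r_p^{X\to Y}(\e)\big)}{\log(1/\e)}=\alpha .
\end{equation}
More precisely, the following hold for all sufficiently small $\e$.
\begin{enumerate}[{\rm(i)}]
\item If $Y$ has martingale cotype $q$, then
\[
\log\frac1{r_p^{X\to Y}(\e)}\lesssim_{n,p,q,Y}
\begin{cases}\e^{-\max\{q,p_*\}},& q\ne p_*,\\ \e^{-q}\log^q(1/\e),& q=p_*.\end{cases}
\]
\item With $\kappa=\max\{4n,q(Y)\}$,
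\[
\log\frac1{r_p^{X\to Y}(\e)}\gtrsim_{n,p,Y}\e^{-\alpha}\log^{-\kappa}(1/\e).
\]
\end{enumerate}
\end{thm}

So the sum $n+q$ in \eqref{old} should be a maximum. In low dimension the exponent is governed by the geometry of the target, and in high dimension it does not depend on the target at all. The statement concerns fixed $X$ and $Y$ as $\e\to0$. We do not track the dependence of the constants on $n$, and we do not claim that the logarithmic factors are optimal.

Part (i) uses the central idea of Hong, Xu and Zhang \cite{HXZ}. They replace one Littlewood-Paley kernel by the supremum over a whole class of kernels, as in Wilson's intrinsic square function \cite{Wil}. They then control this supremum by a positive operator on a tent space, so that no geometric assumption on $Y$ is needed. The intrinsic function dominates every piece in the Calder\'on decomposition of a Lipschitz map, uniformly over a ball of the corresponding size. We can therefore pass from $L^q$ to $L^p$ one scale at a time, whereas \eqref{old} does so once for the whole function. For Hilbert targets, the exponents in (i) can also be read off from \cite{Dor}, up to an arbitrarily small loss.

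Part (ii) needs two examples. The first gives the exponent $p_*$. A bump of height and width $\e$ carries energy about $\e^n$, which suggests that $\e^{-n}$ generations of bumps might fit into one Lipschitz map. But the Lipschitz condition is pointwise, and nested bumps destroy it. We therefore compose the map, at each generation, with a deformation that spreads the excess over a much larger set. Placing each bump in a new orthogonal direction is Nash's device \cite{Nash}, and correcting a pointwise quantity through a divergence equation recalls Moser \cite{Moser}. Divergence and the small capacity of points also underlie examples of Preiss and Ti\v ser \cite{PT}. Here the shape of the bumps has to follow the current metric, and it is selected by an anisotropic heat flow.

The second example gives the exponent $q(Y)$ in an arbitrary superreflexive space. It is a quantitative version of the classical passage from trees to nowhere affine curves. The difficulty is that martingale cotype only provides many jumps on average, while the curve needs them along every path. We couple two martingales so that the losses of one are paid by the gains of the other. The argument also uses submultiplicativity in the manner of Pisier \cite{Pi75} and Maurey's empirical method \cite{Pi81}.

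As an application we obtain a quantitative form of the characterization in \cite{BJLPS}.

\begin{thm}\label{char}
Let $Y$ be an infinite-dimensional Banach space and $2\le q<\infty$. The following are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $Y$ has martingale cotype $s$ for every $s>q$.
\item For every $s>q$ and every $X$ with $\dim X\le q$, one has $r_\infty^{X\to Y}(\e)\ge\exp(-\e^{-s})$ for all small $\e$.
\item For every $s>q$, one has $r_\infty^{\R\to Y}(\e)\ge\exp(-\e^{-s})$ along a sequence $\e\to0$.
\end{enumerate}
The restriction $\dim X\le q$ in {\rm(ii)} cannot be relaxed for any $Y$.
\end{thm}

Section \ref{prelim} collects the tools. Section \ref{upper} proves the approximation estimate and Section \ref{examples} contains the two constructions. Theorem \ref{main} is proved in Section \ref{proof} and Theorem \ref{char} in Section \ref{appl}.

\medskip
\noindent{\bf Notation:} All spaces are real. We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $n,p,q$ and $Y$ but on no other parameter. The letters $c,C$ denote such constants. The Euclidean norm is $|\cdot|$ and $B(x,r)$ is a Euclidean ball. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ is the Hilbert-Schmidt norm, and inequalities are between quadratic forms. By John's theorem we identify $X$ with $\R^n$ so that
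\begin{equation}\label{john}
|x|\le\|x\|_X\le\sqrt n\,|x| .
\end{equation}

\section{Preliminaries}\label{prelim}

\subsection{Martingale cotype}
Let $2\le q<\infty$. A Banach space $Y$ has \emph{martingale cotype $q$} if every finite $Y$-valued martingale satisfies
\[
\sum_k\E\|M_k-M_{k-1}\|^q\le C\sup_k\E\|M_k\|^q .
\]
We use the following results of Pisier; see \cite{Pi75} and \cite[Chapters 10 and 11]{Pi16}.
\begin{enumerate}[(P1)]
\item $Y$ is superreflexive if and only if it has martingale cotype $q$ for some $q<\infty$. It is then reflexive and has Rademacher type $s$ for some $s>1$.
\item $Y$ has martingale cotype $q$ as soon as $\sum_k\E\|M_k-M_{k-1}\|^q$ is uniformly bounded over the martingales with values in the closed unit ball of $Y$.
\end{enumerate}
Property (P2) follows from the usual good-$\lambda$ argument for dyadic martingales, which suffice in the definition.

\subsection{Vector-valued intrinsic square functions}
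Let $\mathcal H$ be the set of $\varphi\in C^1(\R^n)$ supported in $\overline{B(0,2)}$ with $\int\varphi=0$ and $\|\nabla\varphi\|_\infty\le1$. Write $\varphi_t=t^{-n}\varphi(\cdot/t)$ and
\[
A(g)(x,t)=\sup_{\varphi\in\mathcal H}\|\varphi_t*g(x)\|_Y .
\]

\begin{lemma}\label{intrinsic}
If $Y$ has martingale cotype $q$, then for all $g\in L^q(\R^n;Y)$,
\[
\int_0^\infty\!\!\int_{\R^n}A(g)(x,t)^q\,\frac{\dd x\dd t}t\lesssim\|g\|_{L^q(Y)}^q .
\]
\end{lemma}

\begin{proof}
Let $\mathsf P_t$ be the Poisson semigroup. The kernels $\varphi(x-y)$, $\varphi\in\mathcal H$, lie in a fixed multiple of the class used in \cite[Section 4]{HXZ}. By Fubini's theorem, the case $p=q$ of \cite[Theorem 4.1]{HXZ} for this semigroup gives
\[
\iint A(g)^q\,\frac{\dd x\dd t}t\lesssim\iint\|t\partial_t\mathsf P_tg\|_Y^q\,\frac{\dd x\dd t}t,\qquad g\in C_c(\R^n)\otimes Y,
\]
in any Banach space $Y$. Under martingale cotype $q$, the right side is $\lesssim\|g\|^q_{L^q(Y)}$ by the theorem of Mart\'inez, Torrea and Xu \cite{MTX}. Density and Fatou's lemma finish the proof.
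\end{proof}

\subsection{A smooth version of the largest eigenvalue}
For $\beta>0$ and a symmetric $n\times n$ matrix $g$, set
\[
\Phi(g)=\beta^{-1}\log\tr e^{\beta g},\qquad P_g=e^{\beta g}/\tr e^{\beta g}.
\]
The function $\Phi$ is convex and increasing, $\Phi(g+tI)=\Phi(g)+t$, and
\[
\lambda_{\max}(g)\le\Phi(g)\le\lambda_{\max}(g)+\beta^{-1}\log n .
\]
We use it as in \cite{AW}. The Golden-Thompson inequality $\tr e^{A+B}\le\tr(e^Ae^B)$ and the bound $e^t\le1+t+t^2$ for $|t|\le1$ show that, for symmetric $W$ with $\beta\|W\|\le1$,
\begin{equation}\label{GT}
\Phi(g+W)\le\Phi(g)+\tr(P_gW)+\beta\|P_g^{1/2}W\|_2^2 .
\end{equation}

\section{Affine approximation through intrinsic square functions}\label{upper}

\begin{prop}\label{approx}
Let $Y$ have martingale cotype $q$, let $f:B_X\to Y$ be $1$-Lipschitz and let $T\ge2$. There are a ball $B=x+\rho B_X\subset B_X$ with $\rho\gtrsim e^{-T}$ and an affine map $\Lambda$ with $\Lip(\Lambda)\le1$ such that
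\[
\frac1\rho\Big(\fint_B\|f-\Lambda\|_Y^p\Big)^{1/p}\lesssim
\begin{cases}T^{-1/\max\{q,p_*\}},&q\neq p_*,\\ T^{-1/q}\log T,&q=p_*.\end{cases}
\]
\end{prop}

\begin{proof}
Since $p_*<p$ for finite $p$, the case $p<q$ follows from the case $p=q$. So let $p\ge q$, and assume $f(0)=0$. Put $b=1/(4\sqrt n)$, so that $B(0,4b)\subset B_X$. Multiplying $f$ by a cutoff, we get a compactly supported $F:\R^n\to Y$ with $\Lip(F)\lesssim1$ and $F=f$ on $B(0,3b)$. As $Y$ is reflexive, $F$ has bounded partial derivatives almost everywhere. By Lemma \ref{intrinsic}, the function $a=\sum_jA(\partial_jF)$ satisfies
\begin{equation}\label{carleson}
\iint a(y,t)^q\,\frac{\dd y\dd t}t\lesssim1 .
\end{equation}

Fix an even, nonnegative $\phi\in C_c^\infty(B(0,1))$ of integral one, and let $F_t=\phi_t*F$. Then
\[
\partial_tF_t=-\sum_j(z_j\phi)_t*\partial_jF,\qquad t\,\partial_i\partial_jF_t=(\partial_i\phi)_t*\partial_jF .
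\]
The functions $z_j\phi$ and $\partial_i\phi$ have integral zero. Their translates by vectors of length at most one lie in a fixed multiple of $\mathcal H$. Hence $u(y,t)=\|\partial_tF_t(y)\|_Y$ satisfies $u\lesssim1$ and
\begin{equation}\label{pointwise}
u(y,t)+t\|D^2F_t(y)\|\lesssim a(y',t)\qquad\text{whenever }|y-y'|\le t .
\end{equation}

Let $\Lambda_{x,\rho}$ be the first order Taylor polynomial of $F_\rho$ at $x$. Write $\|\cdot\|_{p;x,\rho}$ for the normalized $L^p$ norm on $B(x,\rho)$. Taylor's formula, \eqref{pointwise} and the identity $F_\rho-F=\int_0^\rho\partial_tF_t\dd t$ give
\begin{equation}\label{omega}
\Omega(x,\rho):=\rho^{-1}\|F-\Lambda_{x,\rho}\|_{p;x,\rho}\lesssim a(x,\rho)+\int_0^1\|u(\cdot,s\rho)\|_{p;x,\rho}\dd s .
\end{equation}
For $0<s\le1$ put
\[
m_s(x,\rho)=\Big(\rho^{-n}\int_{B(x,2\rho)}a(y,s\rho)^q\dd y\Big)^{1/q}.
\]
Taking $y'=y$ in \eqref{pointwise} gives $\|u(\cdot,s\rho)\|_{q;x,\rho}\lesssim m_s$. Averaging over $y'\in B(y,s\rho)$ instead gives $\|u(\cdot,s\rho)\|_{\infty;x,\rho}\lesssim\min\{s^{-n/q}m_s,1\}$. By interpolation,
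\begin{equation}\label{onescale}
\|u(\cdot,s\rho)\|_{p;x,\rho}\lesssim\min\{s^{-\sigma}m_s,\ m_s^{q/p}\},\qquad\sigma=\frac nq-\frac np .
\end{equation}

Now choose $(x,\rho)$ at random in $B(0,b)\times[be^{-T},b]$, with law proportional to $\dd x\dd\rho/\rho$. By \eqref{carleson} and Fubini's theorem, $\E a^q\lesssim1/T$ and $\E m_s^q\lesssim1/T$, uniformly in $s$. Insert \eqref{onescale} in \eqref{omega}, using the second bound for $s\le T^{-1/n}$ and the first otherwise. We get
\[
\E\,\Omega\lesssim T^{-1/q}+T^{-1/p_*}+T^{-1/q}\int_{T^{-1/n}}^1s^{-\sigma}\dd s .
\]
The last term is $\lesssim T^{-1/q}$, $T^{-1/q}\log T$ or $T^{-1/p_*}$ according as $\sigma<1$, $\sigma=1$ or $\sigma>1$. These cases are $p_*<q$, $p_*=q$ and $p_*>q$.

Pick $(x,\rho)$ with $\Omega(x,\rho)\le\E\,\Omega$. The ball $x+\rho B_X$ lies in $B(x,\rho)\subset B(0,2b)$ and has volume comparable to that of $B(x,\rho)$. Finally, $DF_\rho(x)$ is an average of derivatives of $f$, so $\Lip(\Lambda_{x,\rho})\le1$.
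\end{proof}

\section{Two families of Lipschitz maps}\label{examples}

Throughout this section $\eta>0$ is sufficiently small and $L=\log(1/\eta)$.

\subsection{Maps into Euclidean spaces}
The constants in this subsection depend only on $n$.

\begin{prop}\label{euclid}
There are $d\in\mathbb N$ and a $2$-Lipschitz map $F:\R^n\to\ell_2^d$ with the following property. For every integer $0\le i\le c\eta^{-n}$, every ball of radius $\sqrt n\,2^{-i}$ contains points $z,z\pm h$ with
\[
|F(z+h)+F(z-h)-2F(z)|\gtrsim\eta L^{-7/2}2^{-i}.
\]
\end{prop}

Set $\delta=\eta^n$, and take $\beta=4nL$ in the definition of $\Phi$, so that $e^{-\beta/4}=\delta$. We begin with a differential inequality with constant coefficients.

\begin{lemma}\label{cell}
Let $S$ be a symmetric matrix with $\delta I\le S\le3I$. There are an orthonormal basis $e_1,\dots,e_n$ and smooth functions $u,\psi:\R^n\to\R$, periodic under the lattice $\sum_i\Z e_i$, such that
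\begin{enumerate}[{\rm(a)}]
\item $|D^ku|\lesssim L^{-3}\eta^{2-k}$ for $1\le k\le3$, and $|D^k\psi|\lesssim L^{-3}\eta^{1-k}$ for $0\le k\le2$;
\item $\psi(0)-\psi(\pm e_n/2)\gtrsim\eta L^{-3}$;
\item $\tr(SD^2u)+L^{3/2}\|S^{1/2}D^2u\|_2^2+L^{1/2}|S^{1/2}\nabla\psi|^2\le\delta$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the basis so that $S=\operatorname{diag}(s_1,\dots,s_n)$ with $s_1\ge\dots\ge s_n$. Let $\theta_\sigma$ be the $1$-periodization of the centered Gaussian density $\gamma_\sigma$ of variance $\sigma^2$. For $0\le k\le3$,
\[
\theta_\sigma\lesssim\max\{1,\sigma^{-1}\},\qquad|\theta_\sigma^{(k)}|^2\lesssim\sigma^{-2k}\max\{1,\sigma^{-1}\}\,\theta_\sigma .
\]
For the second bound, write $\gamma_\sigma^{(k)}(x)=\sigma^{-k}Q_k(x/\sigma)\gamma_\sigma(x)$ with a polynomial $Q_k$, and apply Cauchy-Schwarz to the sum over translates. The periodization of $Q_k(x/\sigma)^2\gamma_\sigma(x)$ is $\lesssim\max\{1,\sigma^{-1}\}$.

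For $\eta^2\le\tau\le T:=1/s_n$, put
\[
\sigma_i^2=\eta^2+2s_i\tau,\qquad h_\tau(x)=\prod_i\theta_{\sigma_i}(x_i),\qquad H(\tau)=\prod_i\max\{1,\sigma_i^{-1}\}.
\]
Then $\partial_\tau h_\tau=\tr(SD^2h_\tau)$. Since $\sigma_i\ge\eta$ and $s_i\sigma_i^{-2}\le1/\tau$, we have for $0\le k\le3$
\begin{equation}\label{heat}
|D^kh_\tau|\lesssim\frac{H(\tau)}{\eta^k},\qquad|S^{1/2}\nabla h_\tau|^2\lesssim\frac{H(\tau)}\tau h_\tau,\qquad\|S^{1/2}D^2h_\tau\|_2^2\lesssim\frac{H(\tau)}{\tau\eta^2}h_\tau .
\end{equation}
Moreover $H(T)=1$, $H(\eta^2)\gtrsim1/\delta$ and $\log(T/\eta^2)\lesssim L$.

Let $\tau_0$ maximize $\tau H(\tau)$ on $[\eta^2,T]$, and put $\mu=\eta^2/(\tau_0H(\tau_0))$. Then
\begin{equation}\label{mu}
\mu\,\tau H(\tau)\le\eta^2\quad(\eta^2\le\tau\le T),\qquad\text{and in particular }\mu\lesssim\delta .
\end{equation}
Define
\[
u=L^{-5}\mu\int_{\tau_0}^T\log(e\tau/\tau_0)\,h_\tau\dd\tau,\qquad\psi=\frac{L^{-3}\eta}{H(\tau_0)}\,h_{\tau_0}.
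\]
Assertion (a) follows from the first bound in \eqref{heat} and from \eqref{mu}.

For (b), the Fourier series of $\theta_\sigma$ gives $\theta_\sigma(0)\gtrsim\max\{1,\sigma^{-1}\}$ for all $\sigma$. For $\sigma^2\le3$ it also gives
\[
\theta_\sigma(0)-\theta_\sigma(1/2)=2\sum_{k\text{ odd}}e^{-2\pi^2\sigma^2k^2}\gtrsim\max\{1,\sigma^{-1}\}.
\]
This applies to $\sigma_n$, because $\tau_0\le1/s_n$.

For (c), put $G=\int_{\tau_0}^Th_\tau\dd\tau/\tau$. Integration by parts in $\tau$ yields
\[
\tr(SD^2u)=L^{-5}\mu\big(\log(eT/\tau_0)h_T-h_{\tau_0}-G\big)\le\delta-L^{-5}\mu\,(h_{\tau_0}+G).
\]
By \eqref{heat}, \eqref{mu} and Cauchy-Schwarz,
\[
\|S^{1/2}D^2u\|_2^2\lesssim\Big(L^{-4}\mu^{1/2}\int_{\tau_0}^Th_\tau^{1/2}\,\frac{\dd\tau}\tau\Big)^2\lesssim L^{-7}\mu G,\qquad|S^{1/2}\nabla\psi|^2\lesssim L^{-6}\mu h_{\tau_0}.
\]
For large $L$ these terms, with the weights in (c), are absorbed by $L^{-5}\mu(h_{\tau_0}+G)$.
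\end{proof}

\begin{lemma}\label{frozen}
Let $0\le g\le2I$ be a constant matrix, and let $u,\psi$ be given by Lemma \ref{cell} for $S=P_gg+\delta I$. Then, at every point,
\[
\Phi\big((I+D^2u)\,g\,(I+D^2u)+\nabla\psi\otimes\nabla\psi\big)\le\max\{1,\Phi(g)+3\delta\}.
\]
\end{lemma}

\begin{proof}
Write $P=P_g$ and $U=D^2u$. The matrix on the left is $g+W$, where
\[
W=gU+Ug+UgU+\nabla\psi\otimes\nabla\psi .
\]
By (a), $\|W\|\lesssim L^{-3}$. If $\lambda_{\max}(g)<1/2$, it follows that $\Phi(g+W)\le1$.

Suppose that $\lambda_{\max}(g)\ge1/2$. We claim that $P\le4S$. On an eigenvector of $g$ with eigenvalue at least $1/4$ we have $P\le4Pg$. On the other eigenvectors, $P\le e^{-\beta/4}=\delta$. This proves the claim.

Since $P$ commutes with $g$, inequality \eqref{GT} gives
\begin{align*}
\Phi(g+W)-\Phi(g)&\le2\tr(PgU)+CL\|P^{1/2}U\|_2^2+C|P^{1/2}\nabla\psi|^2\\
&\le2\tr(SU)+2\delta|\tr U|+4CL\|S^{1/2}U\|_2^2+4C|S^{1/2}\nabla\psi|^2 .
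\end{align*}
By (a) and (c), this is at most $3\delta$ for large $L$.
\end{proof}

Next we allow the metric to vary slowly. For a smooth Euclidean-valued map $f$, write $g_f=(Df)^TDf$.

\begin{lemma}\label{step}
Let $\ell>0$ and $1\le\lambda\le2$. Let $f$ be smooth, with $\Phi(g_f)\le\lambda$ everywhere and $\Lip(g_f)\le\delta^2/\ell$. There are smooth maps $v:\R^n\to\R^n$ and $\Psi:\R^n\to\R^{2^n}$, with $|v|\le\ell$ and $\Lip(\Psi)\le1$, such that $\tilde f=(f\circ(\mathrm{id}+v),\Psi)$ satisfies
\[
\Phi(g_{\tilde f})\le\lambda+C_0\delta,\qquad\Lip(g_{\tilde f})\le C_0/(\eta\ell).
\]
Moreover, every ball of radius $\sqrt n\,\ell$ contains points $z,z\pm h$ with
\[
|\Psi(z+h)+\Psi(z-h)-2\Psi(z)|\gtrsim\eta L^{-3}\ell .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$. Fix a nonnegative $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{\nu\in\Z^n}\chi(x-\nu)^2=1$, and put $\chi_\nu(x)=\chi(\delta x-\nu)$. Let $g_\nu=g_f(\nu/\delta)$, and let $u_\nu,\psi_\nu$ be the functions of Lemma \ref{frozen} for $g_\nu$. Define
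\[
v=\sum_\nu\chi_\nu^2\nabla u_\nu,\qquad\Psi=\Big(\sum_{\nu\equiv\omega\ (\mathrm{mod}\ 2)}\chi_\nu\psi_\nu\Big)_{\omega\in\{0,1\}^n}.
\]
The terms in each coordinate of $\Psi$ have disjoint supports. By (a), we have $|v|\le1$, $\|Dv\|\le1$, $\|D\Psi\|\le1$ and $|D^2v|+|D^2\Psi|\lesssim1/\eta$. Since
\[
g_{\tilde f}=(I+Dv)^Tg_f(x+v)(I+Dv)+(D\Psi)^TD\Psi ,
\]
it follows that $\Lip(g_{\tilde f})\lesssim1/\eta$.

On the support of $\chi_\nu$ we have $g_f(x+v(x))=g_\nu+O(\delta)$. Also
\[
Dv=\sum_\nu\chi_\nu^2D^2u_\nu+O(\delta),\qquad(D\Psi)^TD\Psi=\sum_\nu\chi_\nu^2\,\nabla\psi_\nu\otimes\nabla\psi_\nu+O(\delta).
\]
The quadratic form of $g_f(x+v(x))$ is convex, so
\[
g_{\tilde f}\le\sum_\nu\chi_\nu^2\big((I+D^2u_\nu)g_\nu(I+D^2u_\nu)+\nabla\psi_\nu\otimes\nabla\psi_\nu\big)+C\delta I .
\]
Lemma \ref{frozen}, with the convexity and monotonicity of $\Phi$, gives $\Phi(g_{\tilde f})\le\lambda+C_0\delta$.

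Finally, given $x$, choose $\nu$ with $\chi_\nu(x)^2\ge2^{-n}$. On $B(x,\sqrt n)$ the function $\chi_\nu$ equals $\chi_\nu(x)+O(\delta)$, and one coordinate of $\Psi$ equals $\chi_\nu\psi_\nu$. Take a point $z$ of the period lattice of $\psi_\nu$ with $|z-x|\le\sqrt n/2$, and let $h=e_n/2$ in the corresponding basis. Then (b) and the bound $|\psi_\nu|\lesssim\eta L^{-3}$ give the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{euclid}]
Let $J$ be the least integer with $2^{-J}\le\eta^2\delta^2$, so that $J\lesssim L$. Put $\ell_k=2^{-Jk}$ and $N=\lfloor1/(C_0\delta)\rfloor$. Start from $f_0=0$, and apply Lemma \ref{step} with $\ell=\ell_k$ and $\lambda=1+kC_0\delta$ for $k=0,\dots,N-1$. This is possible because $C_0/(\eta\ell_k)\le\delta^2/\ell_{k+1}$. The final map $f=f_N$ satisfies $g_f\le2I$.

The block of coordinates of $f$ created at step $k$ is
\[
\Psi_k\circ(\mathrm{id}+v_{k+1})\circ\dots\circ(\mathrm{id}+v_{N-1}).
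\]
It differs from $\Psi_k$ by at most $\sum_{j>k}\ell_j\le2\eta^2\ell_k$, which is negligible compared with $\eta L^{-3}\ell_k$. So for $0\le k<N$, every ball of radius $\sqrt n\,\ell_k$ contains a second difference of $f$ of size $\gtrsim\eta L^{-3}\ell_k$.

To fill in the intermediate scales, take the orthogonal sum
\[
F(x)=J^{-1/2}\big(2^{-j}f(2^jx)\big)_{0\le j<J}.
\]
This map is $\sqrt2$-Lipschitz. Its $j$-th block gives the required bound for $i=Jk+j$, and these integers cover $0\le i<JN$.
\end{proof}

\subsection{Curves in a superreflexive space}
In this subsection $Y$ is infinite-dimensional and superreflexive, and the constants depend only on $Y$.

\begin{prop}\label{curve}
There is a $1$-Lipschitz map $\gamma:\R\to Y$ with the following property. For every integer $0\le i\le c\eta^{-q(Y)}$, every interval $E$ of length $6\cdot2^{-i}$ and every affine $\Lambda:\R\to Y$,
\[
\fint_E\|\gamma-\Lambda\|_Y\gtrsim\eta L^{-1}2^{-i}.
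\]
\end{prop}

A \emph{$t$-jump} of a martingale is an index $k$ with $\|M_k-M_{k-1}\|\ge t$. For a Banach space $Z$, let $\mathsf n_Z(t)$ be the supremum of the expected number of $t$-jumps over all finite martingales in the closed unit ball $B_Z$. A martingale is \emph{simple} if its filtration is finite.

\begin{lemma}\label{jumps}
If $Z\subset Y$ is a closed subspace of finite codimension, then $1+\mathsf n_Z(t)\ge t^{-q(Y)}$ for all $0<t<1$.
\end{lemma}

\begin{proof}
Write $\mathsf n=\mathsf n_Z$. We first show that
\begin{equation}\label{submult}
1+\mathsf n(tt')\le(1+\mathsf n(t))(1+\mathsf n(t')).
\end{equation}
Let $(M_k)_{k\le K}$ be a martingale in $B_Z$. By conditioning we may assume that $M_0$ is constant. Generate its steps successively from the increments of a Brownian motion over unit intervals. Then $M_s=\E[M_K\mid\mathcal F_s]$, $0\le s\le K$, extends it to a martingale in $B_Z$ with continuous paths.

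Put $\tau_0=0$, and let $\tau_{j+1}$ be the first $s>\tau_j$ with $\|M_s-M_{\tau_j}\|=t$, or $K$ if there is none. By optional sampling, the number $\nu$ of indices $j\ge1$ with $\tau_j<K$ satisfies $\E\nu\le\mathsf n(t)$. At most $\nu$ intervals $(k-1,k)$ contain some $\tau_j$. Every other such interval lies in some $[\tau_j,\tau_{j+1}]$ with $\tau_j<K$. Conditionally on $\{\tau_j<K\}$, the sequence
\[
t^{-1}\big(M_{(k\vee\tau_j)\wedge\tau_{j+1}}-M_{\tau_j}\big),\qquad0\le k\le K,
\]
is a martingale in $B_Z$. So the expected number of $tt'$-jumps of $(M_k)$ is at most $\mathsf n(t)+(1+\mathsf n(t))\mathsf n(t')$. This is \eqref{submult}.

Suppose the lemma fails for one $t$. By \eqref{submult} and monotonicity, there is $0<s<q(Y)$ such that $\mathsf n(t')\le C_Z\,(t')^{-s}$ for all $0<t'\le2$. Take $s<q<q(Y)$. Integrating in $t'$, we find that $\sum_k\E\|M_k-M_{k-1}\|^q$ is uniformly bounded over martingales in $B_Z$. A stopped simple random walk on a line shows that $q\ge2$. By (P2), $Z$ has martingale cotype $q$. Then so does $Y$, since $Z$ has finite codimension. This contradicts $q<q(Y)$.
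\end{proof}

For a finite-dimensional $Z$ and $x\in B_Z$, let $V_Z(x)$ be the supremum of the expected number of $\eta$-jumps over simple martingales in $B_Z$ starting at $x$. This function is finite, even and nonnegative. It is concave, since two martingales can be mixed by a preliminary step. So its maximum is $K_Z=V_Z(0)$.

The next lemma is the passage from an average to a bound valid for every outcome.

\begin{lemma}\label{couple}
Let $Z_1,Z_2$ be finite-dimensional with $K_{Z_1},K_{Z_2}\ge K\ge5$. Equip $Z_1\times Z_2$ with the maximum norm, let $\mathbf B$ be its unit ball, and put
\[
\Gamma(x)=\sum_{i=1}^2\big(K_{Z_i}-V_{Z_i}(x_i)\big),\qquad x\in\mathbf B .
\]
Suppose that $\Gamma(x)\le K/2$, and let
\[
\mathcal K=\{D:\ x+D\in\mathbf B,\ \Gamma(x+D)\le\Gamma(x)+4\}.
\]
Then there is a finitely valued random vector $U$ with
\[
U\in\mathcal K,\qquad\|U\|=a:=\eta/64,\qquad-\E U\in\mathcal K .
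\]
\end{lemma}

\begin{proof}
Write $V_i=V_{Z_i}$ and $K_i=K_{Z_i}$. The hypothesis gives $V_i(x_i)\ge K_i/2$. Take a simple martingale in $B_{Z_i}$ from $x_i$ whose expected number of $\eta$-jumps is at least $V_i(x_i)-1$. Stop it when its distance from $x_i$ first reaches $\eta/2$ or more, and otherwise at its last step. Let $x_i+d_i$ be the stopped value and $E_i=\{\|d_i\|\ge\eta/2\}$. Up to the stopping time there is at most one $\eta$-jump, and there is none outside $E_i$. Hence
\[
V_i(x_i)-1\le\P(E_i)+\E\big[V_i(x_i+d_i)\one_{E_i}\big]\le(1+K_i)\P(E_i).
\]
It follows that $\P(E_i)\ge1/4$, and
\[
\E d_i=0,\qquad\E\|d_i\|\ge\eta/8,\qquad\E V_i(x_i+d_i)\ge V_i(x_i)-2 .
\]

Let $\xi_i=V_i(x_i+d_i)-\E V_i(x_i+d_i)$. The convex set
\[
\mathcal K_i=\{(d,t):\ x_i+d\in B_{Z_i},\ V_i(x_i+d)\ge V_i(x_i)+t-2\}
\]
contains $0$ and all values of $(d_i,\xi_i)$. If $(D_1,t)\in\mathcal K_1$ and $(D_2,-t)\in\mathcal K_2$, then $(D_1,D_2)\in\mathcal K$. We use this to find a finitely valued random vector $D$, under some probability $\mathbb Q$, with
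\begin{equation}\label{D}
D\in\mathcal K,\qquad\E_{\mathbb Q}D=0,\qquad\E_{\mathbb Q}\|D\|\ge\eta/32 .
\end{equation}

By symmetry assume $\E|\xi_1|\le\E|\xi_2|=:m$. If $m=0$, take $D=(d_1,0)$. Otherwise let $e=\E[d_2\one_{\xi_2>0}]$. Integrating $(d_2,\xi_2)$ over $\{\xi_2>0\}$ and over its complement shows that $\pm(e,m/2)\in\mathcal K_2$. Put
\[
w=\max\{1,|\xi_1|/m\},\qquad D=\frac1w\Big(\frac{d_1}2,\,-\frac{\xi_1}m\,e\Big),\qquad\dd\mathbb Q=\frac w{\E w}\dd\P .
\]
With $t=\xi_1/(2w)$ we have $(D_1,t)\in\mathcal K_1$ and $(D_2,-t)\in\mathcal K_2$. Since $\E w\le2$, all three properties in \eqref{D} hold.

Finally let $E=\{\|D\|\ge a\}$ and $b=\E_{\mathbb Q}[\|D\|\one_E]$, so that $b\ge a$. Take $U=aD/\|D\|$ under the probability $b^{-1}\|D\|\one_E\dd\mathbb Q$. The set $\mathcal K$ is convex and contains $0$. Hence it contains $U$, and it contains $-\E U=(a/b)\,\E_{\mathbb Q}[D\one_{E^c}]$.
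\end{proof}

\begin{proof}[Proof of Proposition \ref{curve}]
Let $K=(4\eta)^{-q(Y)}$ and $N=\lfloor K/8\rfloor$. By (P1), $Y\oplus_\infty Y$ has type $s>1$. For any finitely valued random vector $U$ in its unit ball, the average of $m$ independent copies is at expected distance $\lesssim m^{1/s-1}$ from $\E U$. Fix a power of two $m$, with $\log m\lesssim L$, for which this distance is at most $1/N$. Define $J$ by $2^J=2^{10}m$. Then $J\lesssim L$.

\emph{Step 1: the subspaces.} By Lemma \ref{jumps} with $t=2\eta$, and approximation by simple martingales, every closed subspace of finite codimension contains a finite-dimensional $Z$ with $K_Z\ge K$. We choose such spaces $Z_1,\dots,Z_{2J}$ successively by Mazur's method. After choosing $Z_i$, fix finitely many functionals of norm one that norm $Z_1+\dots+Z_i$ up to a factor $2$, and take all later spaces in their common kernel. Then
\begin{equation}\label{mazur}
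\max_i\|z_i\|\le4\Big\|\sum_iz_i\Big\|,\qquad z_i\in Z_i .
\end{equation}

\emph{Step 2: one curve.} We construct piecewise affine maps $\gamma_0,\dots,\gamma_N:\R\to Z_1\times Z_2$, with $\gamma_0=0$. Let $\ell_k=2^{-Jk}$. On each interval of the grid $\ell_k\Z$, the map $\gamma_k$ will have a constant slope $y$. To the interval we attach a state $x\in\mathbf B$ with
\[
\Gamma(x)\le4k,\qquad\|y-x\|\le k/N .
\]
For $k=0$ all states are $0$.

Let $k<N$ and consider one such interval. Take $U$ from Lemma \ref{couple} at its state $x$. Choose values $U_1,\dots,U_m$ of $U$ whose average $\bar U$ satisfies $\|\bar U-\E U\|\le1/N$. Divide the interval into $2^J$ equal parts. Assign to consecutive groups of four parts the slopes and states
\[
(y+U_j,\ y,\ y-\bar U,\ y)\qquad\text{and}\qquad(x+U_j,\ x,\ x-\E U,\ x),\qquad j=1,\dots,m,
\]
and repeat this pattern $256$ times. The inductive conditions persist. The mean slope over each repetition is $y$, so this defines $\gamma_{k+1}$ with $\|\gamma_{k+1}-\gamma_k\|_\infty\le a\ell_k/256$. Thus $\gamma_N$ is $2$-Lipschitz and $\|\gamma_N-\gamma_k\|_\infty\le a\ell_k/128$.

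Let $1\le k\le N$. Every interval of length $6\ell_k$ contains an interval $E'=[t_0-\ell_k,t_0+\ell_k]$ such that $\gamma_k$ is affine on both halves, with slopes differing by a vector of norm $a$. The function $\omega(t)=\operatorname{sign}(|t-t_0|-\ell_k/2)$ annihilates affine maps on $E'$, and $\|\fint_{E'}\omega\gamma_k\|=a\ell_k/8$. Therefore
\begin{equation}\label{bend}
\Big\|\fint_{E'}\omega\gamma_N\Big\|\ge a\ell_k/10 .
\end{equation}

\emph{Step 3: all scales.} For $0\le j<J$, carry out Step 2 in $Z_{2j+1}\times Z_{2j+2}$. Let $\gamma^{(j)}:\R\to Y$ be the sum of the two components of the resulting curve, and set
\[
\gamma(t)=\frac1{4J}\sum_{j=0}^{J-1}2^{J-j}\gamma^{(j)}(2^{j-J}t).
\]
This map is $1$-Lipschitz. Write $0\le i<JN$ as $i=J(k-1)+j$ with $1\le k\le N$ and $0\le j<J$. Apply \eqref{bend} to the $j$-th term and use \eqref{mazur}. Every interval $E$ of length $6\cdot2^{-i}$ then contains an interval $E'$ of length $2\cdot2^{-i}$ such that, for all affine $\Lambda$,
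\[
3\fint_E\|\gamma-\Lambda\|\ge\Big\|\fint_{E'}\omega\gamma\Big\|\ge\frac{a\,2^{-i}}{160J}.
\]
Here $\omega$ is the test function associated with $E'$. Since $JN\gtrsim\eta^{-q(Y)}$, the proof is complete.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), apply Proposition \ref{approx} with $T$ equal to a large multiple of the claimed bound. For (ii) we treat the two exponents separately.

\emph{The exponent $p_*$.} Take $\eta=\e^{p_*/n}\log^4(1/\e)$, and let $F$ be given by Proposition \ref{euclid}. By Dvoretzky's theorem there is a linear map $R:\ell_2^d\to Y$ with $|z|/4\le\|Rz\|_Y\le|z|/2$. By \eqref{john}, the map $f=RF$ is $1$-Lipschitz on $X$.

Consider a ball $B=y+\rho B_X$ with $C2^{-c\eta^{-n}}\le\rho\le1$, and an affine map $\Lambda$ with $\Lip(\Lambda)\le3$. The ball $B$ contains $B(y,\rho/\sqrt n)$, and second differences of $\Lambda$ vanish. So there is a point $z\in B$ with
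\[
\|f(z)-\Lambda(z)\|_Y\ge\theta\rho,\qquad\theta=c\,\eta L^{-7/2}.
\]
As in \cite[Lemma 4]{HLN}, we use that $f-\Lambda$ is $4$-Lipschitz. It has norm at least $\theta\rho/2$ on the set $z+\frac\theta{16}(B-z)\subset B$, which has relative volume $(\theta/16)^n$. Hence
\[
\frac1\rho\Big(\fint_B\|f-\Lambda\|_Y^p\Big)^{1/p}\gtrsim\theta^{1+n/p}=\theta^{n/p_*}\gtrsim\e\log^{1/2}(1/\e).
\]
For small $\e$, this shows that \eqref{def} fails on all such balls. Therefore
\begin{equation}\label{low1}
\log\frac1{r_p^{X\to Y}(\e)}\gtrsim\eta^{-n}=\e^{-p_*}\log^{-4n}(1/\e).
\end{equation}

\emph{The exponent $q(Y)$.} Take $\eta=C_1\e\log(1/\e)$ with $C_1$ large. Let $\gamma$ be given by Proposition \ref{curve} and put $f(x)=\gamma(x_1)$. This map is $1$-Lipschitz on $X$. A ball $B=y+\rho B_X$ contains a coordinate cube of side $2\rho/n$. If $C2^{-c\eta^{-q(Y)}}\le\rho\le1$, choose $i$ with $6\cdot2^{-i}\le2\rho/n<12\cdot2^{-i}$. Apply Proposition \ref{curve} on the lines of the cube parallel to the first axis, and integrate in the other variables. For every affine $\Lambda$ we get
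\[
\frac1\rho\fint_B\|f-\Lambda\|_Y\ge c\,\eta L^{-1}>\e ,
\]
provided $C_1$ is large enough. So \eqref{def} fails for every $p\ge1$, and
\begin{equation}\label{low2}
\log\frac1{r_p^{X\to Y}(\e)}\gtrsim\eta^{-q(Y)}\gtrsim\e^{-q(Y)}\log^{-q(Y)}(1/\e).
\end{equation}

Estimates \eqref{low1} and \eqref{low2} prove (ii). Finally, \eqref{limit} follows from (ii) and from (i) applied with $q$ decreasing to $q(Y)$.
\end{proof}

\section{Applications}\label{appl}

\begin{proof}[Proof of Theorem \ref{char}]
(i)$\Rightarrow$(ii). The space $Y$ is superreflexive and $q(Y)\le q$. So for $p=\infty$ and $\dim X\le q$, the limit in \eqref{limit} is at most $q$.

(ii)$\Rightarrow$(iii). Take $X=\R$.

(iii)$\Rightarrow$(i). By monotonicity, $r_\infty^{\R\to Y}(\e)>0$ for all $\e$. Hence $Y$ is superreflexive by \cite{BJLPS}. The limit in \eqref{limit} for $X=\R$ and $p=\infty$ equals $q(Y)$, and by (iii) it is at most $q$.

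The last assertion follows from \eqref{low1} with $p=\infty$, whose proof used only that $Y$ is infinite-dimensional.
\end{proof}

For $1<s<\infty$, an infinite-dimensional $L^s$ space has martingale cotype $\max\{2,s\}$ and no smaller one. Theorem \ref{main} therefore gives the following.

\begin{corollary}
Let $\dim X=n$, let $Y$ be an infinite-dimensional $L^s$ space with $1<s<\infty$, and let $1\le p\le\infty$. Put $\alpha=\max\{2,s,p_*\}$. Then for all small $\e$,
\[
\exp\big(-\e^{-\alpha}\log^C(1/\e)\big)\le r_p^{X\to Y}(\e)\le\exp\big(-\e^{-\alpha}\log^{-C}(1/\e)\big).
\]
In particular, for uniform approximation of Hilbert-valued maps the exponent is $\max\{2,n\}$.
\end{corollary}

\begin{remark}
Write $q=q(Y)$ and suppose that $n>q$. As a function of $p$, the exponent in \eqref{limit} equals $q$ up to the Sobolev exponent $p=nq/(n-q)$. Beyond that point it increases strictly, and it reaches $n$ at $p=\infty$. For $n\le q$ it equals $q$ for every $p$.
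\end{remark}

\end{document}
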